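\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\M}{\mathbf M}
\newcommand{\Nn}{\mathbf N}
\newcommand{\m}{\mathbf m}
\newcommand{\n}{\mathbf n}
\newcommand{\ii}{\mathbf i}
\newcommand{\pa}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Intersection homology is the homology of almost all cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact complex variety with arbitrary singularities. We prove that, for $p<2$ close to $2$, the homology of $p$-almost all chains of $X$, in the sense of Fuglede, is the intersection homology of $X$ in the middle perversity. The coefficients may be the integers, a finite field, or any local system on a dense Zariski open subset of the regular locus. As a consequence, a homology class lifts to intersection homology if and only if its $p$-modulus is positive. With integer coefficients the isomorphism fails for $p\ge2$.
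\end{abstract}

\maketitle

\section{Introduction}

Goresky and MacPherson defined intersection homology by restricting the way in which chains may meet the strata of a singular space \cite{gm1,gm2}. At the same time, Cheeger found that on spaces with conical singularities these restrictions are imposed by the metric: square integrable forms compute the groups of middle perversity \cite{ch}. Cheeger, Goresky and MacPherson conjectured that the metric of every complex projective variety has this property \cite{cgm}. Hsiang and Pati treated normal surfaces \cite{hp}, and Ohsawa treated isolated singularities \cite{oh}.

The difficulty is that singularities are seldom metrically conical. In \cite{v1}, Valette removed every assumption on the metric type by constructing Lipschitz retractions of subanalytic germs, and showed that bounded forms compute intersection cohomology in the maximal perversity. He later dealt with $L^p$ forms for $p$ large or close to $1$ \cite{v3,v4}. These exponents give the extreme perversities. The middle perversity, which is the one that matters in algebraic geometry, lies at the exponent $2$.

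There is a second limitation. Differential forms see real coefficients only, whereas much of the use of intersection homology involves the integers or a field of positive characteristic. One can instead measure the size of chains, as in the metric homology of Birbrair and Brasselet \cite{bb} or in vanishing homology \cite{v2}. The resulting groups are invariants of the metric type and are not topological invariants. Xia \cite{xia} has described intersection homology by rectifiable currents, keeping the stratification and the perversity in the definition.

In this paper we show that the metric of a complex variety determines its middle intersection homology, \emph{for all singularities and all coefficients}. Following Fuglede \cite{fu}, a family of chains is $p$-negligible if some function $\rho\in L^p$ has infinite integral over each of its members. We discard such families and take the homology of what remains. For $p$ slightly smaller than $2$, the result is intersection homology (Theorem \ref{main}). In particular, the classes that come from intersection homology are characterized by their extremal length (Theorem \ref{modulus}). Moduli of homology classes have been studied on manifolds \cite{kp,lo}, and cochains in $L^p$ on metric spaces in \cite{rw}.

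On a cone of complex dimension $n$ the statement is easy to guess. The function $|x|^{-n}$ is in $L^p$ for $p<2$, so conical chains of dimension at most $n$ are negligible. By H\"older's inequality, those of higher dimension are not negligible if $p>2n/(n+1)$. This is the middle perversity. A general singularity, however, contains thin zones which shrink at many different rates. We prove that they cost only an arbitrarily small power of the scale when $p$ is close to $2$. This takes the form of a weighted deformation theorem, in the spirit of \cite{ff}, for degenerating families of varieties (Theorem \ref{induction}). The proof is an induction on the dimension, based on Lipschitz vector fields and on the Artin--Grothendieck vanishing theorem. It uses neither K\"ahler identities nor resolution of singularities.

Our theorem is a counterpart, for arbitrary coefficients, of the conjecture of \cite{cgm}. We make no claim on that conjecture itself, which concerns forms and the exponent $2$. In fact the integral statement is false for $p=2$ (Proposition \ref{sharp}).

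The results are stated in section 2. Section 3 contains the Lipschitz geometry and section 4 the sheaf theory. The proofs are completed in section 5. Two appendices list the standard facts that we use.

\section{Definitions and the main results}

Let $X$ be a compact analytic subset, of pure dimension $n$, of a complex manifold endowed with a Riemannian metric. Let $\Sigma\subset X$ be a nowhere dense closed analytic subset containing the singular locus. Set $M=X\setminus\Sigma$, and let $\G$ be a local system of abelian groups on $M$. The main case is $\Sigma=X_{sing}$, $\G=\Z$.

\subsection{The homology of almost all chains.}
A \textbf{$k$-chain} on an open set $U\subset X$ is a locally rectifiable $k$-dimensional $\G$-chain on the manifold $U\cap M$ whose boundary is locally rectifiable (see Appendix II). All nonzero coefficients are given the norm $1$. The measure $\|c\|$ of a chain $c$ is thus the Hausdorff measure $\mathcal H^k$ on the set where its coefficient is nonzero. The \textbf{support} of $c$ is the closure in $U$ of the support of $\|c\|$.

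A \textbf{$p$-weight} is a Borel function $\rho:X\to[0,\infty]$ whose norm $\|\rho\|_p$ in $L^p(X,\mathcal H^{2n})$ is finite. Functions which agree almost everywhere are not identified. We set
\[
\M_\rho(c)=\int\rho\,d\|c\|,\qquad \Nn_\rho(c)=\M_\rho(c)+\M_\rho(\pa c),
\]
and call $c$ \textbf{$\rho$-finite} if $\Nn_\rho(c)<\infty$. The $\rho$-finite chains with compact support in $U$ form a complex $C^\rho_\bullet(U)$, whose homology is denoted by $H^\rho_\bullet(U)$.

Write $\rho\preceq\rho'$ if $\rho\le C\rho'$ for some constant $C$. Then $C^{\rho'}_\bullet(U)\subset C^\rho_\bullet(U)$. Every \emph{countable} set of $p$-weights has an upper bound, namely a series $\sum\varepsilon_i\rho_i$ with small positive coefficients. The weights $\rho\ge1$ are cofinal, and we use only those in the following definition.

\begin{dfn}
The \textbf{homology of $p$-almost all chains} of $U$ is
\[
H^{(p)}_k(U;\G)=\varprojlim_\rho H^\rho_k(U),
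\]
the limit being taken over the $p$-weights.
\end{dfn}

If $\G$ is a constant group $G$, the set $\Sigma$ plays no role. Indeed, $1/d(\cdot,\Sigma)$ is a $p$-weight for $p<2$. For $\rho$ above it, $C^\rho_\bullet(X)$ consists of all the $\rho$-finite rectifiable $G$-chains of the metric space $X$, with their boundary taken in $X$ (Lemma \ref{removable}).

\subsection{Intersection homology and the main theorems.}
Choose a complex analytic Whitney stratification of $X$ whose open part is $M$. A piecewise linear $k$-chain is allowable if it meets each stratum of complex codimension $e\ge1$ in dimension less than $k-e$. The allowable chains with compact support in $U$ and allowable boundary form a complex. Its homology $IH_\bullet(U;\G)$ is \textbf{intersection homology in the middle perversity} \cite{gm1,gm2}.

\begin{thm}\label{main}
There is $p_0<2$, depending only on $X$ and $\Sigma$, such that for every $p\in(p_0,2)$, every local system $\G$, every open set $U\subset X$ and every $k$,
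\[
H^{(p)}_k(U;\G)\simeq IH_k(U;\G).
\]
These isomorphisms commute with inclusions of open sets. More precisely, the inverse system $(H^\rho_k(U))_\rho$ is isomorphic, as a pro-group, to the single group $IH_k(U;\G)$.
\end{thm}

The last assertion implies that for $\rho$ large, and then $\rho'$ large, the image of $H_k^{\rho'}(U)\to H_k^\rho(U)$ is $IH_k(U;\G)$.

Let now $G$ be an abelian group and $\alpha\in H_k(X;G)$. The \textbf{$p$-modulus} of $\alpha$ is the infimum of $\|\rho\|_p^p$ over the weights such that $\M_\rho(c)\ge1$ for all rectifiable cycles $c$ of $X$ representing $\alpha$.

\begin{thm}\label{modulus}
For $p\in(p_0,2)$ the following are equivalent.
\begin{enumerate}[(i)]
\item The class $\alpha$ belongs to the image of $IH_k(X;G)\to H_k(X;G)$.
\item Every $p$-weight is integrable over some cycle representing $\alpha$.
\item The $p$-modulus of $\alpha$ is positive.
\end{enumerate}
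\end{thm}

For $X$ projective and $G=\Q$, the image in (i) is the lowest term $W_{-k}H_k(X;\Q)$ of Deligne's weight filtration \cite{we}, and it contains the classes of algebraic cycles \cite{bbfgk}. The pure part of homology thus consists exactly of the classes of positive $p$-modulus.

\begin{pro}\label{sharp}
For the projective closure of $\{xyz=t^4\}\subset\C^4$, with $\Sigma=X_{sing}$ and $\G=\Z$, the conclusion of Theorem \ref{main} fails for every $p\ge2$.
\end{pro}

\noindent\textbf{Notations and conventions.}
\emph{Definable} means globally subanalytic (Appendix I). Chains and weights are not assumed to be definable. We write $B(x,s)$ for an open Euclidean ball, and $X_R=X\cap B(0,R)$ if $X\subset\C^N$. The bracket $[\mathcal P]$ is $1$ if the statement $\mathcal P$ is true and $0$ otherwise. The constants $C$, and those implied by $\lesssim$, may depend on $p$ and on the family of varieties under study. They never depend on the member of the family or on $\G$.

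\section{Lipschitz product structures}

This section shows that, away from finitely many points, a complex variety is the product of a square with a hyperplane section. The size of the product is comparable to the distance to these points, uniformly in families.

\subsection{Models.}
A \textbf{model} of dimension $n$ is a closed analytic subset $X$ of $B(0,1)\subset\C^N$, of pure dimension $n$, together with a filtration
\[
X=X^n\supset X^{n-1}=\Sigma\supset\dots\supset X^0
\]
by closed analytic subsets, such that the $X^d\setminus X^{d-1}$ are complex manifolds of dimension $d$ (or empty) forming a Whitney stratification. We write $T_y$ for the tangent space at $y$ to the stratum of $y$.

A \textbf{family of models} is a definable family of such data. Its parameter $b$ is usually omitted. All definable objects attached to a model are understood to depend definably on $b$.

If $x\in X$, if $B(x,s)\subset B(0,1)$, and if $H$ is a complex hyperplane through $x$ transverse to the strata in $B(x,s)$, then $(X\cap H-x)/s$ defines a model of dimension $n-1$. As $(b,x,s,H)$ varies we get a family, the \textbf{family of slices}.

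\subsection{Tangent vector fields.}
The next proposition belongs to the theory of Lipschitz stratifications \cite{mo,pa,hy}. Since uniformity is essential for us, we give a direct proof. It relies on the following finiteness principle.

\begin{thm}[{\cite[Theorem 1.1]{fs}}]\label{fs}
Let $F$ assign a nonempty compact convex subset of $\R^m$ to each point of a metric space. If $F$ has a $\lambda$-Lipschitz selection on every set of at most $2^m$ points, then $F$ has a $C(m)\lambda$-Lipschitz selection.
\end{thm}

\begin{pro}\label{field}
Given a family of models, there are a constant $C$ and definable finite sets $P\subset\overline X$ with the following property. Put
\[
r(x)=\min(1,d(x,P)).
\]
For every $x\in X\setminus P$ there is a $C/r(x)$-Lipschitz vector field $V$ on $X$, tangent to the strata, such that $V(x)$ is a unit vector $v(x)$ which depends definably on $x$.
\end{pro}

\begin{proof}
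Let $m=4^N$. Let $\ell(x)$ be the supremum (zero if there is none) of the $t\in(0,1]$ for which some unit vector $v_0\in T_x$ satisfies the following: for all $y_1,\dots,y_m\in X$ there are $v_i\in T_{y_i}$ such that, with $y_0=x$,
\begin{equation}\label{select}
|v_i-v_j|\le|y_i-y_j|/t\qquad(0\le i,j\le m).
\end{equation}
The function $\ell$ is definable. If $\ell(x)>0$, choose $v_0=v(x)$ definably for $t=\ell(x)/2$. Apply Theorem \ref{fs} with $F(x)=\{v_0\}$ and $F(y)=T_y\cap\overline B(0,1+2/t)$ for $y\ne x$. We get a field with Lipschitz constant $C/\ell(x)$. It remains to find $P$ such that $r\lesssim\ell$.

\smallskip
\emph{Claim. Let $\Gamma\subset X$ be definable of dimension at most $1$, and let $t:\Gamma\to(0,1]$ be definable with $t>\ell$. Both may depend on extra parameters. Then there is a definable finite set $P_\Gamma\subset\overline\Gamma$ such that $d(x,P_\Gamma)\lesssim t(x)$ on $\Gamma$.}

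\smallskip
Cut $\Gamma$ into points and $C^1$ arcs $y_0(s)$, each contained in a stratum and parametrized by a real coordinate so that $1\le|y_0'|\le\sqrt{2N}$. Take $v_0=y_0'/|y_0'|$. Since $t>\ell$, we can choose definably $y_1(s),\dots,y_m(s)$ for which \eqref{select} has no solution. By (S1) and (S2) of Appendix I, there is a definable finite set $S$, containing the ends of the interval, outside of which each $y_i$ is $C^1$, stays locally in one stratum, and satisfies
\[
|y_i'-y_j'|\le C|y_i-y_j|/d(s,S).
\]
The vectors $v_i=y_i'/|y_0'|$ belong to $T_{y_i}$ and do not solve \eqref{select}. Hence $d(s,S)\le Ct(y_0(s))$, which proves the claim.

\smallskip
For $t\in(0,1]$ let $Z_t=\{\ell<t\}$. Two points of a connected component of $Z_t$ are joined in $Z_t$ by a curve taken from a definable family. By the claim, this curve is covered by a bounded number of balls of radius $Ct$. As it is connected, the components of $Z_t$ have diameter $\lesssim t$. Their number is bounded. In particular $\{\ell=0\}$ is finite.

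Choose definably a point in each component of each $Z_t$. These points form a definable set $\Gamma$ of dimension at most $1$. Apply the claim to $\Gamma\setminus\{\ell=0\}$ and the function $\min(1,2\ell)$, and let $P$ be the union of the resulting set with $\{\ell=0\}$. If $\ell(x)<t\le1$, then $x$ is within $Ct$ of a point $y\in\Gamma\cap Z_t$, and $d(y,P)\lesssim t$. Thus $r\lesssim\ell$.
\end{proof}

The set $P$, whose cardinality is bounded, and the function $r$ are fixed from now on.

\subsection{Product charts.}

\begin{pro}\label{chart}
There are constants $\lambda_*>0$ and $L\ge1$ with the following property. Let $x\in X_{0.95}\setminus P$, $s\le\lambda_*r(x)$ and $H=x+v(x)^\perp$. Then $H$ is transverse to the strata in $B(x,s)$, and there is an $L$-bi-Lipschitz homeomorphism $\Phi$ from
\[
(-s,s)^2\times\big(X\cap H\cap B(x,s)\big)
\]
onto an open subset of $X$, preserving the strata, with $\Phi(0,x)=x$. The image of $(-s,s)^2\times(X\cap H\cap B(x,s/2))$ contains $X\cap B(x,s/L)$.
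\end{pro}

\begin{proof}
Extend $V$ to $\C^N$ with the same Lipschitz constant, and write $v=v(x)$. On a ball about $x$ of radius comparable to $r(x)$ we have $|V-v|\le1/2$. There, the field $W=V/\langle V,v\rangle$ is bounded by $3$, is $C/r(x)$-Lipschitz, and satisfies $\langle W,v\rangle=1$ for the Hermitian product.

The strata are complex, so both $W$ and $iW$ are tangent to them. This gives transversality. The set of times at which a trajectory lies in $X^d$ is closed. It is also open, by tangency and uniqueness of trajectories. The flows $\varphi$ and $\psi$ of $W$ and $iW$ therefore preserve the strata.

Set $\Phi(s_1,s_2,y)=\varphi_{s_1}\psi_{s_2}(y)$. Since $\langle\Phi-x,v\rangle=s_1+is_2$, the inverse of $\Phi$ is obtained by reading off $(s_1,s_2)$ and flowing backwards. Gronwall's lemma bounds the Lipschitz constants of both maps.
\end{proof}

\section{Cochains defined almost everywhere}

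Inverse limits are not exact, so it is convenient to dualize. Let $I$ be an injective abelian group, and set
\[
\F^k(U)=\varinjlim_\rho\Hom(C_k^\rho(U),I).
\]
We write $\F_p$ when the exponent has to be specified. This construction is local, is invariant under bi-Lipschitz homeomorphisms preserving $M$, and makes sense on products of a model with intervals.

\subsection{First properties.}
We have $C^\rho(U\cap U')=C^\rho(U)\cap C^\rho(U')$, and slicing gives $C^\rho(U\cup U')=C^\rho(U)+C^\rho(U')$. Moreover $C^\rho$ commutes with directed unions. It is therefore a cosheaf with injective extension maps, and $\Hom(C^\rho,I)$ is a complex of flabby sheaves \cite[Chapter VI]{br}. Countable sets of weights have upper bounds, so the limit over $\rho$ commutes with countable products. Since open covers have countable subcovers, $\F$ is also a complex of flabby sheaves. Consequently, for $Z$ closed in $U$,
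\begin{equation}\label{dual}
H^k_Z(U;\F)=\varinjlim_\rho\Hom\Big(H_k\big(C^\rho(U)/C^\rho(U\setminus Z)\big),I\Big).
\end{equation}

Every group embeds in an injective one. Hence a map between groups of the form \eqref{dual} is zero for all $I$ if and only if, for every $\rho$, there is $\rho'$ such that the corresponding map from $\rho'$-homology to $\rho$-homology is zero. Likewise, isomorphisms for all $I$ correspond to isomorphisms of pro-groups. We use this dictionary freely.

\begin{lem}\label{poincare}
Let $J$ be a bounded open interval. The projection $\pi:J\times U\to U$ induces an isomorphism $H^\bullet(U;\F)\to H^\bullet(J\times U;\F)$. In particular, on $M$ the complex $\F$ is a resolution of the local system $\Hom(\G,I)$, for every finite $p\ge1$.
\end{lem}

\begin{proof}
Given a $p$-weight $\rho$ on $J\times U$, put $\bar\rho(y)=\int_J\rho(s,y)\,ds$. Choose $s_0$ such that $\rho(s_0,\cdot)\in L^p$, and let $\nu=\bar\rho+\rho(s_0,\cdot)$. The inclusion $\iota$ of $U$ at the level $s_0$ maps $\nu$-finite chains to $\rho$-finite chains, and $\pi\iota=\mathrm{id}$. The linear homotopy between the identity and $\iota\pi$ turns a chain $c$ into a chain whose $\rho$-mass is at most $\M_{\bar\rho\circ\pi}(c)$. Thus every $(\rho+\nu\circ\pi)$-finite cycle $c$ is homologous to $\iota_*\pi_*c$ in $C^\rho$, and $\pi_*$ is an isomorphism of pro-groups. The last assertion follows by applying this $2n$ times to a cube.
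\end{proof}

\subsection{Deligne's conditions.}\label{deligne}
Let $\mathcal A$ be a complex of sheaves in nonnegative degrees which resolves a local system on $M$. Let $x$ be a point of a stratum of complex codimension $e\ge1$. \textbf{Deligne's conditions} at $x$ are
\[
\mathcal H^k(\mathcal A)_x=0\quad\text{for }k\ge e,\qquad
\mathcal H^k_{X^{n-e}}(\mathcal A)_x=0\quad\text{for }k\le e.
\]
If they hold everywhere, $\mathcal A$ is obtained from $\mathcal A|_M$ by successive direct images and truncations \cite{gm2}, \cite[Chapter V]{bo}. By adjunction, if $\mathcal B$ resolves a local system on $M$ and satisfies the first condition, then in the derived category
\begin{equation}\label{unique}
\Hom(\mathcal B,\mathcal A)=\Hom(\mathcal B|_M,\mathcal A|_M).
\end{equation}
These facts are formal and require no finiteness assumption.

Let $\IC$ be the complex of flabby sheaves obtained by applying $\Hom(\cdot,I)$ to the intersection chains. It resolves $\Hom(\G,I)$ on $M$, and it satisfies Deligne's conditions by the cone formula. So, \emph{$\F$ satisfies Deligne's conditions on an open set if and only if it is isomorphic to $\IC$ there}. We need two more properties of $\IC$, for a model of dimension $n\ge1$.

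First, $\IC[n]$ is a weakly constructible perverse sheaf. The Artin--Grothendieck theorem \cite[Theorems 10.3.8 and 10.3.12]{ks} gives, for every open ball $B\subset B(0,1)$,
\begin{equation}\label{artin}
H^k(X\cap B;\IC)=0\quad(k>n),\qquad H^k_c(X\cap B;\IC)=0\quad(k<n).
\end{equation}

Second, suppose that $B=B(x,s)$ with $x\in X$, and that all spheres about $x$ of radius at most $s$ are transverse to the strata. Then $X\cap B$ is a stratified cone, and the groups in \eqref{artin} are the stalk and the costalk of $\IC$ at $x$. Whatever the stratum of $x$, they then vanish \emph{for $k=n$ as well}. Moreover, restriction from $X\cap B\setminus\{x\}$ to any concentric open shell is an isomorphism in cohomology.

\section{Computation of the groups $H^{(p)}$}

\subsection{The deformation property.}
The following property says that a chain can be deformed, at a controlled cost, into a chain which is not much larger than its boundary.

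\begin{dfn}
A pair of open sets $U\subset U'$ has \textbf{property $(D_K)$} if for every weight $\rho$ on $U$ with $\|\rho\|_p\le1$ there is a weight $\sigma$ on $U'$ with $\|\sigma\|_p\le K$ such that the following holds. For every $\sigma$-finite chain $c$ on $U'$ there is a chain $w$ on $U$ such that, on $U$,
\[
\M_\rho(w)\le\Nn_\sigma(c),\qquad
\M_\rho(c-\pa w)\le\M_\sigma(\pa c)+K\,[\Nn_\sigma(c)\ge1].
\]
\end{dfn}

Supports need not be compact here. The inequalities persist if $\sigma$ and $K$ are increased. A weight of norm $K_1\ge1$ is handled by multiplying $\sigma$ and $K$ by $K_1$. One may shrink $U$ or enlarge $U'$, and a bi-Lipschitz map changes $K$ by a bounded factor.

\begin{lem}\label{product}
Let $J=(-1,1)$. If $U\subset U'$ has $(D_K)$ with $K\ge1$, then $J\times U\subset J\times U'$ has $(D_{CK})$.
\end{lem}

\begin{proof}
Given $\rho$, define $\bar\rho$ as in Lemma \ref{poincare}, and let $\sigma_0$ be the weight that $(D_K)$ associates with $\bar\rho$. Put $\sigma=C(\sigma_0+\bar\rho)\circ\pi$. Given $c$, choose a level $s_0$ at which the slice $c^0$ of $c$ satisfies $\Nn_{\sigma_0}(c^0)\le\Nn_\sigma(c)$ and $\M_{\sigma_0}(\pa c^0)\le\M_\sigma(\pa c)$.

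For a chain $a$, let $Sa$ be the chain swept out by pushing $a\res\{s>s_0\}$ to the right end of $J$ and $a\res\{s<s_0\}$ to the left end. With suitable orientations, the homotopy formula gives
\[
c=\pa Sc+S\pa c+J\times c^0,\qquad\M_\rho(Sa)\le\M_{\bar\rho\circ\pi}(a).
\]
Let $w^0$ be the chain that $(D_K)$ provides for $c^0$, and set $w=Sc-J\times w^0$. Then $c-\pa w=S\pa c+J\times(c^0-\pa w^0)$. Since $\M_\rho(J\times a)=\M_{\bar\rho}(a)$, both inequalities follow after increasing $C$.
\end{proof}

\begin{thm}\label{induction}
Consider a family of models of dimension $n$. There are $p_0<2$, a definable function $\delta=\delta(b)\in(0,1]$, and positive numbers $C(p)$, $\eta(p)$, with $\eta(p)\to0$ as $p\to2$, such that for all $p\in(p_0,2)$, all $b$ and all $\G$:
\begin{enumerate}
\item[$(A_n)$] The complex $\F$ satisfies Deligne's conditions on $X_{0.8}$.
\item[$(B_n)$] The pair $X_{1/2}\subset X$ has property $(D_K)$ with $K=C(p)\,\delta^{-\eta(p)}$.
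\end{enumerate}
\end{thm}

For $n=0$, the set $X$ has a bounded number of points and we take $\sigma=1$, $w=0$. We now fix a family of dimension $n\ge1$ and assume the theorem for its family of slices. The induction step occupies the next three subsections. We shall decrease $\delta$ and increase $p_0$ finitely many times.

\subsection{Deformation away from $P$.}
We may assume that $\delta<1/100$ and that for $x\in P\cap B(0,0.9)$ the following holds: $r=|\cdot-x|$ on $B(x,\delta)$, and the spheres about $x$ of radius at most $\delta$ are transverse to the strata.

For $j\ge0$, put $r_j=2^{-j}$ and $A_j=X\cap\{r_j/2<r\le r_j\}$. By (S4), the volume of $A_j$ is $\lesssim r_j^{2n}$. Hence $\|1/r\|_p\lesssim1$, and we add $1/r$ to all $p$-weights from now on. By Lemma \ref{removable}, there is then no difference between $\rho$-finite chains on $X$ and on $X\setminus P$.

A sequence $(K_j)$ is \textbf{moderate} if
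\[
K_j\le C(p)\,(\delta r_j)^{-\eta(p)},\qquad\text{with }\eta(p)\to0\text{ as }p\to2,
\]
where $C(p)$ and $\eta(p)$ are independent of $b$, $j$ and $\G$. The symbol $K_j$ stands for bounds of this form, and $K$ for $K_0$. They may change from line to line. A \textbf{moderate weight} is a Borel function $\tau\ge1$ such that $r_j^{-2n/p}\|\tau\|_{L^p(A_j)}$ is moderate. For a $k$-chain $c$ we use the scale-free masses
\[
\m_j^\tau(c)=r_j^{-k}\int_{A_j}\tau\,d\|c\|,\qquad
\n_j^\tau(c)=\m_j^\tau(c)+\m_j^\tau(\pa c).
\]
A bar denotes the sum over the indices $j-1$, $j$, $j+1$.

\begin{lem}\label{local}
There is $\kappa\in(0,1)$ such that, for each fixed small $\lambda>0$ and all $y\in X_{0.9}\cap A_j$, the pair
\[
X\cap B(y,\kappa\lambda r(y))\subset X\cap B(y,\lambda r(y)),
\]
rescaled by $1/r(y)$, has property $(D_{K_j})$ with $(K_j)$ moderate.
\end{lem}

\begin{proof}
Take $\kappa=1/(100L^2)$. For $x\in X_{0.95}\setminus P$, consider the slice of Proposition \ref{chart} with $s=\lambda r(x)/(8L)$. Let $\delta'(x)$ be the value at this slice of the definable function given by $(B_{n-1})$. Apply Lemma \ref{product} twice and use the chart $\Phi$. If $|x-y|<\kappa\lambda r(y)$, we obtain the desired property at $y$ with the constant $C\delta'(x)^{-\eta}$.

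Let $f(y)$ be the supremum of $\delta'(x)$ over these $x$. This function is definable, positive and lower semicontinuous. Its infimum over the compact set $X\cap\{|y|\le0.9,\ r\ge t\}$ is therefore positive, and is nondecreasing in $t$. By (S3), after decreasing $\delta$, it is at least $\delta t^\mu$ for a fixed integer $\mu$.
\end{proof}

We glue these local deformations by a version with estimates of Weil's \v Cech--de Rham argument.

\begin{pro}\label{glue}
For every moderate weight $\tau$ there is a moderate weight $\tau^+\ge\tau$ with the following property. Let $R\le0.9$, and let $c$ be a chain on $X_R\setminus P$ such that all the $\n_j^{\tau^+}(c)$ are finite. Then there is a chain $w$ on $X_{R-0.01}\setminus P$ such that, for all $j$,
\begin{align}
\m_j^\tau(w)&\le\bar\n_j^{\tau^+}(c),\label{w1}\\
\m_j^\tau(c-\pa w)&\le\bar\m_j^{\tau^+}(\pa c)+K_j\,[\bar\n_j^{\tau^+}(c)\ge1].\label{w2}
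\end{align}
The moderate bounds for $\tau^+$ and $K_j$ depend only on the bound for $\tau$.
\end{pro}

\begin{proof}
\emph{The covering.} Fix a small $\lambda_0\le10^{-3}$, and put $\lambda_{q+1}=\kappa\lambda_q/10$ and $\theta=\lambda_{2n+1}$. Cover $X_{0.9}\setminus P$ by balls $B(x_i,\theta r(x_i)/2)$ centred in this set, a bounded number of which meet each $A_j$. Let $B_i=X\cap B(x_i,\theta r(x_i))$.

Consider the multi-indices $\ii=(i_0,\dots,i_q)$, repetitions allowed, such that $B_\ii=\bigcap_lB_{i_l}$ is nonempty. For $q\le2n$, let $U_\ii\subset U'_\ii$ be the pair of Lemma \ref{local} for $y=x_{i_0}$ and $\lambda=\lambda_q$. Then $B_\ii\subset U_\ii$. Also $U'_\ii\subset U_{\mathbf j}$ whenever $\mathbf j$ is obtained from $\ii$ by deleting an index.

Put $\tau_{2n+1}=\tau$. Going downwards, let $\tau_q$ be the sum of $\tau_{q+1}$ and of the weights which the deformation properties of the rescaled pairs $U_\ii\subset U_\ii'$, $\ii=(i_0,\dots,i_q)$, associate with $\tau_{q+1}$. All these weights are moderate and independent of $c$.

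\smallskip
\emph{Ascent.} We keep only the $B_i$ that meet $\Omega=X_{R-0.01}\setminus P$. Let $\check d$ be the \v Cech differential, which commutes with $\pa$. Set $a^0_i=c$ on $U_i'$. Given $a^q_\ii$ on $U'_\ii$, the deformation property yields $w^q_\ii$ on $U_\ii$. Put
\[
c^q=a^q-\pa w^q,\qquad a^{q+1}=\check dw^q.
\]
Then $\check da^q=0$, $\pa c^q=\pa a^q$ and $\pa a^{q+1}=-\check dc^q$. For reasons of dimension, $w^{2n}=0$.

Near a given $B_\ii$ meeting $A_j$, rescale the metric by $1/r_j$. Let $E=\Nn_{\tau_0}(c)$ and $E'=\M_{\tau_0}(\pa c)$, computed on the union of the neighbouring sets $U_i'$. The relations above give, by induction on $q$,
\begin{equation}\label{kinds}
\Nn_{\tau_{q+1}}(w^q_\ii)\le K_jE,\qquad
\Nn_{\tau_{q+1}}(c^q_\ii)\le K_jE'+K_j[K_jE\ge1].
\end{equation}
Here we use that $[t\ge1]\le t$, so that a bound of the second kind implies one of the first kind.

\smallskip
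\emph{Descent.} Restrict all chains to the sets $B_\ii\cap\Omega$, and keep \eqref{kinds} for the weight $\tau$ only. Suppose that $\check dw^q=0$ for some $q\ge1$, as is the case for $q=2n$. Then $\check dc^q=0$ too.

Choose successively radii $s_i\in(\theta r(x_i)/2,\theta r(x_i))$, and let $Z_i=B(x_i,s_i)\setminus\bigcup_{l<i}B(x_l,s_l)$. A bounded number of our chains live near $B_i$, and each chain is cut a bounded number of times. By (C2), the radii can thus be chosen so that restriction to $Z_i$ multiplies the rescaled norms $\Nn_\tau$ of the $w^q_\ii$ and $c^q_\ii$ by a bounded factor. Set
\[
u_{\mathbf j}=\sum_iw^q_{i\mathbf j}\res Z_i,\qquad
v_{\mathbf j}=\sum_ic^q_{i\mathbf j}\res Z_i.
\]
The $Z_i$ partition $\Omega$, so $\check du=w^q$ and $\check dv=c^q$. Replace
\[
w^{q-1}\ \text{ by }\ w^{q-1}-\pa u-v,\qquad c^{q-1}\ \text{ by }\ c^{q-1}+\pa v.
\]
The relation $c^{q-1}=a^{q-1}-\pa w^{q-1}$ persists. So do the bounds \eqref{kinds}, with one more layer of neighbours in $E$ and $E'$. Moreover $\check dw^{q-1}$ is now $a^q-\pa w^q-c^q=0$.

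After $2n$ steps the $w^0_i$ glue into a chain $w$ on $\Omega$, and the $c^0_i$ glue into $c-\pa w$. The sets $U_i'$ that enter the estimates near a point $y$ lie within $r(y)/100$ of $y$. We sum over the balls meeting $A_j$, and take $\tau^+=K_j\tau_0$ on $A_j$.
\end{proof}

To pass between the two kinds of weights, put
\[
a=\frac{2n}p-n>0,\qquad\beta_k=k-\frac{2n}p=k-n-a.
\]
We take $p_0$ so close to $2$ that $a+\eta<1/2$ for the finitely many exponents $\eta$ met below. If $\|\rho\|_p\le K$, the weight $\hat\rho=1+r^{2n/p}\rho$ is moderate, and for every $k$-chain $c$
\begin{equation}\label{conv1}
\M_\rho(c)\lesssim\sum_jr_j^{\beta_k}\m_j^{\hat\rho}(c).
\end{equation}
Conversely, let $\tau$ and $(K_j)$ be moderate. The function $\sigma$ equal to $CK_jr_j^{1-2n/p}\tau$ on $A_j$ satisfies $\|\sigma\|_p\le\sum_jK_jr_j\le K$, and
\begin{equation}\label{conv2}
\sum_jK_jr_j^{\beta_{k+1}}\bar\m_j^\tau(c)\le\M_\sigma(c)
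\end{equation}
for every $k$-chain $c$. For $k<n$ we have $\beta_{k+1}<0$, and therefore
\begin{equation}\label{conv3}
\sum_j\bar\m_j^\tau(c)\le\M_\sigma(c)\qquad(k<n).
\end{equation}
We say that a $p$-weight \textbf{controls} $\tau$ if it is at least such a $\sigma$.

\subsection{Proof of $(A_n)$.}
Near a point of $\Sigma\cap X_{0.9}\setminus P$, the space $X$ is the product of a square with a slice, and the codimensions of the strata are preserved. Deligne's conditions hold there by Lemma \ref{poincare} and $(A_{n-1})$. Thus $\F\simeq\IC$ on $X_{0.9}\setminus P$, for every exponent in $(p_0,2)$.

Let $x\in P\cap\Sigma\cap X_{0.8}$, and regard it as a stratum of codimension $n$. By section \ref{deligne}, $\IC$ satisfies Deligne's conditions for this finer stratification too. It is therefore enough to check them for $\F$ at $x$. Put $U_s=X\cap B(x,s)$, where $8s\le\delta$. By \eqref{dual}, we have to find for each $p$-weight $\rho$ a $p$-weight $\rho'$ such that:
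\begin{enumerate}[(a)]
\item for $k\ge n$, every cycle of $C_k^{\rho'}(U_s)$ bounds in $C^\rho(U_{8s})$;
\item for $k\le n$, every germ at $x$ of $\rho'$-finite $k$-cycle is the boundary of a germ of $\rho$-finite chain.
\end{enumerate}
We may assume that $\|\rho\|_p\lesssim1$. Let $\nu$ be a $p$-weight controlling $\hat\rho^+$, and set $U^*=U_s\setminus\{x\}$.

\smallskip
\emph{Proof of} (a). Let $T_1,T_2,\dots$ be disjoint open shells of $U^*$ tending to $x$. Let $W_i$ be the smallest shell containing $T_i$ and $T_{i+1}$, and let $W_0$ be the shell formed by $T_1$ and the part of $U_s$ beyond it. The inclusions of these shells in $U^*$ induce isomorphisms of pro-groups. Since countable sets of weights have upper bounds, there are $\rho'\succeq\nu_1\succeq\nu$ such that, for all $i$:
\begin{itemize}
\item a cycle of $C^{\nu_1}(W_i)$ which bounds in $C^{\nu_1}(U^*)$ bounds in $C^\nu(W_i)$;
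\item a chain of $C^{\rho'}(U^*)$ whose boundary lies in $T_i$ is the sum of a chain of $C^{\nu_1}(T_i)$ and a boundary of $C^{\nu_1}(U^*)$.
\end{itemize}

Let $z\in C_k^{\rho'}(U_s)$ be a cycle. For $i\ge1$, let $z_i$ be its part outside a generic sphere lying in $T_i$, and let $u_i\in C^{\nu_1}(T_i)$ be such that $z_i-u_i$ bounds in $C^{\nu_1}(U^*)$. Put $z_0=u_0=0$. The cycle $(z_{i+1}-u_{i+1})-(z_i-u_i)$ is supported in $W_i$, so it is the boundary of some $c_i\in C^\nu(W_i)$. The sum $c=\sum c_i$ is locally finite on $U^*$, and $\pa c=z$.

The mass of $c$ may be infinite. We apply Proposition \ref{glue} to $c$, with $\tau=\hat\rho$. The chain $c'=c-\pa w$ has boundary $z$ and vanishes where $r>4s$. By \eqref{w2}, \eqref{conv1} and \eqref{conv2},
\[
\M_\rho(c')\lesssim\M_\nu(z)+\sum_jK_jr_j^{\beta_{k+1}}<\infty,
\]
because $\beta_{k+1}\ge1-a$. The restriction of $c'$ to $U_{8s}$ is the required chain.

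\smallskip
\emph{Proof of} (b) \emph{for $k<n$}. Take $\rho'=\nu$. By slicing, represent the germ by a chain $c\in C_k^\nu(U_s)$ such that $\pa c=0$ near $x$. Apply Proposition \ref{glue} with $\tau=\hat\rho$. By \eqref{conv3}, the right side of \eqref{w2} is zero for $j$ large, so $c=\pa w$ near $x$. By \eqref{w1}, \eqref{conv1} and \eqref{conv2}, $\M_\rho(w)$ is finite.

\smallskip
\emph{Proof of} (b) \emph{for $k=n$}. This is the critical degree, since the loss $\eta(p)$ may exceed the gain $a$. We use a second exponent. Let $\rho_1$ be the weight that (a) associates with $\rho$.

For $q\in(p,2)$, every $q$-weight is a $p$-weight, whence a morphism $\F_q\to\F_p$. By \eqref{unique}, it is a quasi-isomorphism on $U^*$. Consequently there are a $q$-weight $\nu_q$, with $\|\nu_q\|_q\lesssim1$, and a $p$-weight $\rho_2\succeq\rho_1+\nu_q$ such that:
\begin{equation}\label{pq}
\begin{gathered}
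\text{a cycle of $C_{n-1}^{\rho_2}(U^*)$ which bounds in $C^{\nu_q}(U^*)$}\\
\text{also bounds in $C^{\rho_1}(U^*)$.}
\end{gathered}
\end{equation}
Apply Proposition \ref{glue} \emph{with the exponent $q$} to $\tau=1+r^{2n/q}\nu_q$. By H\"older's inequality,
\[
\|r^{-n}\tau^+\|_{L^p(A_j)}\le C(q)\,r_j^{\,a}(\delta r_j)^{-\eta(q)},
\]
and $\eta(q)$ does not depend on $\nu_q$. We can therefore fix $q$ beforehand so that $\eta(q)<a$. Then $\rho'=\rho_2+r^{-n}\tau^+$ is a $p$-weight.

Let $c\in C_n^{\rho'}(U_s)$ be a cycle near $x$. Then $\n_j^{\tau^+}(c)\to0$, so $c=\pa w$ on a punctured neighbourhood of $x$, with $w$ of finite $\nu_q$-mass on each $A_j$. For a small generic $t$, the slice $z=\pa(c\res\{r<t\})$ is $\rho_2$-finite and, up to sign, bounds the slice of $w$. By \eqref{pq}, $z=\pa u$ with $u\in C_n^{\rho_1}(U^*)$. The cycle $c\res\{r<t\}-u$ coincides with $c$ near $x$, and it bounds a $\rho$-finite chain by (a). This proves $(A_n)$. \qed

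\subsection{Proof of $(B_n)$.}
We now know that $\F\simeq\IC$ on $X_{0.8}$, so the vanishing theorem applies to our chains. It provides no estimate. The estimates will be recovered from Proposition \ref{glue}.

\begin{lem}\label{stein}
For every $p$-weight $\nu$ there is a $p$-weight $\nu^\sharp\ge\nu$, with $\|\nu^\sharp\|_p\le\|\nu\|_p+1$, with the following properties. Let $x\in P$, and let $s$ be rational with $B(x,3s)\subset B(0,0.8)$.
\begin{enumerate}[(i)]
\item If $k>n$, every cycle of $C_k^{\nu^\sharp}(X\cap B(x,s))$ bounds in $C^\nu(X\cap B(x,s))$.
\item If $k<n$ and $c$ is a $\nu^\sharp$-finite $k$-cycle on $X\cap B(x,3s)$, there is $w\in C^\nu(X\cap B(x,3s))$ such that $c=\pa w$ on $B(x,s/2)$.
\end{enumerate}
If $3s\le\delta$, both statements also hold for $k=n$.
\end{lem}

\begin{proof}
Statement (i) is the first half of \eqref{artin}. The map from cohomology with supports in $\overline B(x,s/2)$ to cohomology with supports in $\overline B(x,s)$ factors through $H_c^k(X\cap B(x,s);\F)$, so it is zero for $k<n$. Statement (ii) follows from \eqref{dual}, after cutting $c$ along a sphere of radius between $2s$ and $3s$. For $3s\le\delta$ the balls are cones, and the degree $n$ is allowed. There are countably many balls, so one weight serves for all. We add a small multiple of it to $\nu$.
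\end{proof}

We also use the following remark. For $0<d<1$ there are a rational $s\in[d,Cd]$ and a subset $P'\subset P$ such that
\begin{equation}\label{merge}
\begin{gathered}
\text{the balls $B(x,s/2)$, $x\in P'$, cover $\{r\le d\}$,}\\
\text{and the balls $B(x,3s)$, $x\in P'$, are disjoint.}
\end{gathered}
\end{equation}
Indeed, $P$ has bounded cardinality, so we can choose $s\ge4d$ such that no distance between two points of $P$ lies in $[s/4,6s]$. We then keep one point in each cluster.

\begin{pro}\label{SB}
For every $\rho$ with $\|\rho\|_p\lesssim1$ there is $\sigma\ge\rho$, with $\|\sigma\|_p\le K$, such that for $R\in\{0.7,\,0.8\}$:
\begin{enumerate}[(1)]
\item If $z$ is a cycle on $X_R$ with $\M_\sigma(z)<1$, then $z=\pa w$ on $X_{R-0.1}$, with $\M_\rho(w)\le\M_\sigma(z)$.
\item If $c$ is a $\sigma$-finite chain on $X_R$, there is a $\rho$-finite chain $w$ on $X_{R-0.1}$ such that $\M_\rho(c-\pa w)\le\M_\sigma(\pa c)+K$.
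\end{enumerate}
\end{pro}

\begin{proof}
Let $\tau_1=\hat\rho^+$, and let $\nu\ge\rho$ be a $p$-weight of norm at most $K$ controlling $\tau_1$. Put
\[
\tau_2=\tau_1+\widehat{\nu^\sharp},\qquad\tau_3=\tau_2^+.
\]
Fix a small constant $\gamma>0$. Let $j(k)$ be the first index such that $r_j\le\gamma$ if $k\ne n$, and such that $r_j\le\gamma\delta$ if $k=n$. We choose $\sigma\ge\nu^\sharp$ controlling $\tau_3$, and so large that for all $k$-chains $z$
\begin{equation}\label{large}
\sum_{j\le j(k)}\bar\m_j^{\tau_3}(z)\le\M_\sigma(z)\qquad(k\ge n).
\end{equation}
This is compatible with $\|\sigma\|_p\le K$. For $k>n$ the number of terms is bounded, and for $k=n$ the cost in norm is $\sum_{j\le j(n)+1}K_jr_j^a\le K$.

Below, each use of Proposition \ref{glue} decreases $R$ by $0.01$. We apply Lemma \ref{stein} only to those balls of \eqref{merge} that meet $B(0,R-0.05)$. If $\gamma$ is small, their triples lie in $B(0,R-0.01)$, and $3s\le\delta$ when $k=n$. Constant factors are absorbed in $\sigma$ at the end.

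\smallskip
\emph{A first deformation.} In case (1) let $z$ be the given cycle, and in case (2) let $z=\pa c$. Call an index $j$ \emph{heavy} if $\bar\m_j^{\tau_3}(z)\ge1$. Proposition \ref{glue}, with $\tau=\tau_2$, gives a chain $w_1$ such that $z'=z-\pa w_1$ satisfies
\begin{equation}\label{first}
\m_j^{\tau_2}(z')\le K_j\,[j\text{ is heavy}],\qquad
\M_{\nu^\sharp}(w_1)\lesssim\M_\sigma(z).
\end{equation}
The second bound follows from \eqref{w1}, \eqref{conv1} and \eqref{conv2}. Again by \eqref{conv2},
\begin{equation}\label{pay}
K_jr_j^{\beta_{\dim z+1}}\le\M_\sigma(z)\qquad\text{if $j$ is heavy.}
\end{equation}

\smallskip
\emph{Proof of} (1). Let $k=\dim z$. If no index is heavy, then $z'=0$ and we take $w=w_1$. By \eqref{conv3}, this is always the case when $k<n$.

Otherwise $k\ge n$. Let $h$ be the first heavy index and $d=r_h$. By \eqref{large} we have $h>j(k)$, and $z'$ is supported in $\{r\le d\}$. For a generic $t<d$, the cycle
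\[
z''=z-\pa(w_1\res\{r>t\})
\]
is $\nu^\sharp$-finite and supported in $\{r\le d\}$. By \eqref{merge} and Lemma \ref{stein}(i), it bounds a $\nu$-finite chain $w''$ supported in $\{r\le Cd\}$. The chain $w_2=w''-w_1\res\{r\le t\}$ is supported in the same set and has boundary $z'$. All the $\n_j^{\tau_1}(w_2)$ are finite.

Apply Proposition \ref{glue} to $w_2$, with $\tau=\hat\rho$. We get a chain $w_3$ with boundary $z'$. By \eqref{w2} and \eqref{first}, $\m_j^{\hat\rho}(w_3)\le K_j$ for all $j$, and this mass is zero for $j<h-C$. Since $\beta_{k+1}\ge1-a$, we obtain from \eqref{pay}
\[
\M_\rho(w_3)\lesssim\sum_{j\ge h-C}K_jr_j^{\beta_{k+1}}\lesssim K_hr_h^{\beta_{k+1}}\le\M_\sigma(z).
\]
We take $w=w_1+w_3$.

\smallskip
\emph{Proof of} (2). Let $k=\dim c$. If $k>n$, we apply Proposition \ref{glue} directly to $c$, with $\tau=\hat\rho$. Since $\sum_jK_jr_j^{\beta_k}\le K$, the assertion follows from \eqref{conv1} and \eqref{conv2}.

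Let $k\le n$. The cycle $z=\pa c$ has dimension less than $n$, so by \eqref{conv3} only finitely many indices are heavy. Let $h$ be the largest among these indices and $j(k)$. The chain $c-w_1$ is $\nu^\sharp$-finite, and its boundary $z'$ vanishes on $\{r\le r_h/2\}$.

Apply \eqref{merge} with $d$ a small fixed multiple of $r_h$, so that the balls $B(x,3s)$ lie in this set. Lemma \ref{stein}(ii) gives a $\nu$-finite chain $w_2$ such that $c_2=c-w_1-\pa w_2$ vanishes on $\{r\le d\}$. Apply Proposition \ref{glue} to $c_2$, with $\tau=\hat\rho$. We get a chain $w_3$ such that $w_3$ and $c_3=c_2-\pa w_3$ vanish on $A_j$ for $j>h+C$, and $\m_j^{\hat\rho}(c_3)\le K_j$ for all $j$. Since $\beta_k<0$,
\[
\M_\rho(c_3)\lesssim\sum_{j\le h+C}K_jr_j^{\beta_k}\lesssim K_hr_h^{\beta_k}.
\]
If $h$ is heavy, this is at most $\M_\sigma(\pa c)$ by \eqref{pay}. If $h=j(k)$, it is at most $K$: for $k<n$ the index $h$ is bounded, and for $k=n$ we have $r_h^{\beta_n}\lesssim\delta^{-a}$, where $a\to0$ as $p\to2$. We take $w=w_2+w_3$, so that $c-\pa w=w_1+c_3$.
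\end{proof}

\begin{proof}[End of the proof of Theorem \ref{induction}]
By homogeneity, Proposition \ref{SB} applies to weights of norm at most $K$. Let it associate $\sigma_1$ with $\rho$, and $\sigma_2$ with $\sigma_1$. Let $c$ be $\sigma_2$-finite.

Suppose that $\Nn_{\sigma_2}(c)<1$. By (1), there is $c'$ on $X_{0.7}$ with $\pa c'=\pa c$ and $\M_{\sigma_1}(c')\le\M_{\sigma_2}(\pa c)$. Then $\M_{\sigma_1}(c-c')\le\Nn_{\sigma_2}(c)<1$. By (1) again, $c-c'=\pa w$ on $X_{0.6}$, with $\M_\rho(w)\le\Nn_{\sigma_2}(c)$.

Suppose that $\Nn_{\sigma_2}(c)\ge1$. By (2), there is a $\sigma_1$-finite chain $w_1$ on $X_{0.7}$ such that $c'=c-\pa w_1$ satisfies $\M_{\sigma_1}(c')\le\M_{\sigma_2}(\pa c)+K$. Applying (2) to $w_1$, we get $w$ on $X_{0.6}$ with $\pa w=c-c'$ and
\[
\M_\rho(w)\le\M_{\sigma_1}(c-c')+K\le(1+2K)\,\Nn_{\sigma_2}(c).
\]
In both cases the weight $\sigma=(1+2K)\sigma_2$ has the properties required in $(B_n)$.
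\end{proof}

\subsection{Proofs of the main theorems.}

\begin{proof}[Proof of Theorem \ref{main}]
Cover the compact variety $X$ by finitely many sets which, in local coordinates, are the parts $X_{0.8}$ of definable models. By Theorem \ref{induction}, for $p$ close to $2$ the complex $\F$ satisfies Deligne's conditions on $X$. Hence $\F\simeq\IC$, naturally in $I$ by \eqref{unique}. Taking cohomology on $U$ gives
\[
\varinjlim_\rho\Hom(H^\rho_k(U),I)\simeq\Hom(IH_k(U;\G),I),
\]
naturally in $U$ and in the injective group $I$. Both sides are left exact functors of $I$ on the category of all abelian groups. The isomorphism thus extends to that category, by injective resolutions. Yoneda's lemma turns it into an isomorphism of pro-groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modulus}]
Let $\mathcal R(U)$ be the complex of all rectifiable $G$-chains of $X$ with rectifiable boundary and compact support in $U$. Small balls of $X$ admit Lipschitz deformation retractions onto their centres \cite{v1}. The flabby complex $\Hom(\mathcal R,I)$ is therefore a resolution of the constant sheaf $\Hom(G,I)$. This identifies the homology of $\mathcal R(X)$ with $H_\bullet(X;G)$.

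By Lemma \ref{removable}, $C^\rho\subset\mathcal R$ for $\rho$ large. This inclusion, and that of intersection chains in all piecewise linear chains, give two morphisms from the constant sheaf to $\F\simeq\IC$. They agree on $M$, hence everywhere by \eqref{unique}. So the isomorphism of Theorem \ref{main} commutes with the maps to $H_k(X;G)$. For $\rho$ large, $H_k^\rho(X)$ and $IH_k(X;G)$ thus have the same image there, which proves that (i) and (ii) are equivalent.

The equivalence of (ii) and (iii) is Fuglede's criterion \cite{fu}: a family of measures has $p$-modulus zero if and only if some $p$-weight has infinite integral for each of them.
\end{proof}

\subsection{The exponent $2$.}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $U=\{xyz=t^4\}\subset\C^4$. The map $(u,v,w)\mapsto(u^4,v^4,w^4,uvw)$ identifies $U$ with $\C^3/\Gamma$. Here $\Gamma\simeq(\Z/4)^2$ is the group of diagonal matrices of determinant $1$ whose entries are fourth roots of unity. It acts freely on the complement of the three axes, which is $2$-connected. Thus
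\[
H_2(U_{reg};\Z)=H_2(\Gamma;\Z)=\Lambda^2\Gamma=\Z/4.
\]
Let $T$ be a torus on which $t$, $|x|$ and $|y|$ are nonzero constants. Its fundamental group surjects onto $\Gamma$, so $[T]$ is a generator.

The map $H_2(U_{reg})\to IH_2(U)$ is injective, because $IH_k(U,U_{reg})=0$ for $k\le3$. Indeed, by the cone formula the origin contributes only in degrees at least $4$. The three singular curves contribute only in degrees at least $3$, and their contribution in degree $3$ comes from $H_2$ of a three-dimensional lens space, which is zero.

We show that $[T]$ vanishes in $H^{(p)}_2(U)$ for $p\ge2$. For $\theta\in\R/2\pi\Z$ and $\lambda,\mu\in[1,1.1]$, consider the $3$-chain
\[
c_{\theta,\lambda,\mu}:\quad(t,x,y)=(se^{i\theta},s^\lambda e^{i\varphi},s^\mu e^{i\psi}),\qquad0<s<1/2.
\]
On the region covered by these chains the function $z=t^4/(xy)$ has bounded gradient, so we may compute volumes in $\C^3$. The volume element of the chain is $\lesssim s^{\lambda+\mu}\,ds\,d\varphi\,d\psi$. That of $\C^3$ is
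\[
s^{1+2\lambda+2\mu}(\log s)^2\,ds\,d\theta\,d\lambda\,d\mu\,d\varphi\,d\psi.
\]
For $\rho\in L^2$, the Cauchy--Schwarz inequality gives
\[
\int\M_\rho(c_{\theta,\lambda,\mu})\,d\theta\,d\lambda\,d\mu
\lesssim\|\rho\|_2\Big(\int_0^{1/2}\frac{ds}{s(\log s)^2}\Big)^{1/2}<\infty.
\]
Cutting a generic one of these chains at a generic value of $s$, we obtain a $\rho$-finite chain whose boundary is a torus $T$. This holds for all $p$-weights $\rho$. By Lemma \ref{poincare}, the system $(H_2^\rho(U_{reg}))_\rho$ is isomorphic to $H_2(U_{reg})$. It follows that the map $H^{(p)}_2(U_{reg})\to H^{(p)}_2(U)$ is zero, whereas the corresponding map in intersection homology is not.
\end{proof}

\section{Appendix I: definable sets}

Globally subanalytic sets form a polynomially bounded o-minimal structure. We use the following facts, for sets and functions depending definably on a parameter $b$.

\begin{enumerate}[(S1)]
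\item Sets described by first order formulas in definable sets are definable, and choices can be made definably. The number of connected components is bounded in a definable family. Two points of a component can be joined by a curve depending definably on them. Functions of one variable are $C^1$ outside a definable finite set. See \cite{vdd}.
\item If $f(b,s)$ is definable, with $s\in\R$, there are a constant $C$ and definable finite sets $S_b\subset\R$ such that $|\pa_sf|\le C|f|/d(s,S_b)$ for $s\notin S_b$.
\item If $f(b,t)>0$ is definable and nondecreasing in $t\in(0,1]$, there are an integer $\mu$ and a definable function $\delta(b)>0$ such that $f(b,t)\ge\delta(b)t^\mu$.
\item If the sets $Y_b$ have dimension at most $l$, then $\mathcal H^l(Y_b\cap B(x,s))\le Cs^l$.
\end{enumerate}

Facts (S2) and (S3) follow from the preparation theorem \cite{pa,lr}. On each of finitely many cells, it writes $f=A(b)|s-\theta(b)|^qu(b,s)$, with $q\in\Q$ and with $u$, $1/u$ and $(s-\theta)\pa_su$ bounded. Fact (S4) follows from (S1) and the Cauchy--Crofton formula.

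\section{Appendix II: rectifiable chains}

We refer to \cite{fl,wh,dh} for rectifiable chains with coefficients in a complete normed abelian group. Here the norm is the discrete one. Chains and their boundaries are local objects, so locally rectifiable chains on a manifold, with coefficients in a local system, are defined by gluing. We use the following facts, for any nonnegative Borel function $\rho$.

\begin{enumerate}[(C1)]
\item We have $\|c+c'\|\le\|c\|+\|c'\|$. A chain vanishes on an open set if its measure does.
\item If $f$ is Lipschitz, then for almost every $t$ the restriction $c\res\{f<t\}$ and the slice $c^t=\pa(c\res\{f<t\})-(\pa c)\res\{f<t\}$ are chains. They satisfy $\pa(c^t)=-(\pa c)^t$ and
\[
\int\M_\rho(c^t)\,dt\le C\operatorname{Lip}(f)\,\M_\rho(c).
\]
\item Chains can be multiplied by intervals, and pushed forward by locally Lipschitz maps which are proper on their support. The usual boundary and homotopy formulas hold. By the area formula, $\M_\rho(f_*c)\le\int(\rho\circ f)\,Jf\,d\|c\|$, where $Jf$ is the tangential Jacobian.
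\end{enumerate}

\begin{lem}\label{removable}
Let $Z$ be a finite set, or let $Z=\Sigma$ and $\G$ be constant. Let $c$ be a chain on $M\setminus Z$ such that $\M_{1+1/d(\cdot,Z)}(c)$ and $\M_1(\pa c)$ are finite. Then the extension of $c$ by zero across $Z$ has as its boundary the extension of $\pa c$.
\end{lem}

\begin{proof}
Slice by $d(\cdot,Z)$. By (C2), $\int_0^1\M_1(c^t)\,dt/t<\infty$, so $\M_1(c^{t_i})\to0$ for some sequence $t_i\to0$. The chains $c\res\{d(\cdot,Z)>t_i\}$ and their boundaries converge in mass to $c$ and $\pa c$ respectively.
\end{proof}

The $t$-neighbourhood of $\Sigma$ in $X$ has volume $O(t^2)$. This is why $1/d(\cdot,\Sigma)$ is a $p$-weight for $p<2$.

\end{document}
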